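\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\gothm}{\mathfrak{m}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\hM}{\widehat{M}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Good formal structures for difference equations\\ in several variables}
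\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We resolve the turning points of linear difference systems in any number of
variables. For any finite set of commuting automorphisms of an integral
noetherian scheme, we show that after one equivariant blowup, a difference
module splits formally into pure modules at every fixed point. For
$q$-difference systems, this yields a complete Levelt--Turrittin normal form
after a toric modification, and so establishes the $q$-analogue of Sabbah's
conjecture. For additive and mixed systems, we obtain a normal form after a
second, formal, modification.
\end{abstract}

\tableofcontents

\section{Introduction}

A linear differential, difference or $q$-difference system in one variable has
a formal normal form at a singular point. After a root of the local parameter
is extracted, the system becomes a direct sum of regular systems twisted by
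systems of rank one. For difference and $q$-difference equations, see
\cite{birkhoff, turrittin, praagman1, sauloy, vdpr}.

In several variables, such a decomposition can fail at certain points, called
turning points. For flat meromorphic connections, Sabbah \cite{sabbah}
conjectured (for surfaces) that these can be removed by blowing up. This was
proved in all dimensions by Kedlaya \cite{good1, good2, good3} and Mochizuki
\cite{mochizuki}.

This paper treats the corresponding problem for compatible systems of
difference equations, such as the contiguity relations of hypergeometric and
$q$-hypergeometric integrals. The closest earlier work that we know is that of
Adams \cite{adams}, Aomoto \cite{aomoto} and Sabbah \cite{sabbah-q} on partial
$q$-difference systems, that of Praagman \cite{praagman2} on formal
decompositions of commuting difference operators, and the theory of systems of
rank one \cite{loeser-sabbah}. To our knowledge, the literature contains no
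resolution of turning points for difference systems of arbitrary rank, even
in two variables.

\subsection{Slopes and normal forms}

Let a finitely generated abelian group $\Lambda$ act on an integral noetherian
scheme $X$. Let $M$ be a finite dimensional vector space over the function
field of $X$, with a semilinear action of $\Lambda$. Our main result
(Theorem~\ref{T:main}) provides an equivariant blowup of $X$ such that at each
fixed point, the completion of $M$ is a direct sum of pure modules with
strictly increasing slopes. Purity means that there is a free lattice which a
subgroup of finite index preserves up to scalars. No hypothesis is made on the
characteristic or on the automorphisms; for instance, they may be arbitrary
commuting formal diffeomorphisms.

Suppose next that $\Lambda$ is generated by the operators
$\sigma_i: x_i \mapsto qx_i$ for $i=1,\dots,n$, where $q$ is not a root of
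unity. Then the blowup can be taken to be toric. At each fixed point, after
ramification, the matrix of $\sigma_i$ becomes block diagonal with blocks
\[
x_1^{b_{1i}} \cdots x_n^{b_{ni}}\, C_i,
\]
where $C_i$ is constant and $(b_{ji})$ is a symmetric rational matrix attached
to the block (Theorem~\ref{T:q}). So the slopes of the theory in one variable
are replaced by quadratic forms.

Finally, suppose that some or all of the operators are shifts
$x_i \mapsto x_i+1$, in characteristic $0$. The main result then reduces the
problem to the one for connections, and we again obtain a decomposition into
twists of regular systems (Theorem~\ref{T:mixed}). This last result is weaker
in two respects: it uses a second modification, defined only over the
completion at a fixed point of the first, and it describes the action of a
subgroup of finite index.

The slopes of a single operator can be read from a Newton polygon. The
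difficulty with several operators is to find free lattices adapted to all of
them, using only algebraic blowups, when the summands that carry these
lattices exist only formally. We deal with this by describing a finite set of
algebraic data, in the exterior powers of $M$, which forces the decomposition
to exist. The use of exterior powers to isolate slopes is familiar from the
theory of $F$-crystals \cite{katz}. The data involve a choice of generators
for a subgroup of $\Lambda$, and we make this choice separately at each
invariant valuation. We then pass to a global statement by compactness of the
space of valuations. That step is due to Zariski; it is used in the same way
for isocrystals in \cite[\S 3.3]{semistable2} and for connections in
\cite{good2}.

\subsection{Structure of the paper}

Section~\ref{sec:review} sets up the language of fixed points and lattices.

Section~\ref{sec:local} states the main theorem, gives the algebraic criterion
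for a decomposition, and reduces the theorem to a statement about one
valuation.

Section~\ref{sec:solution} proves that statement.

Section~\ref{sec:forms} derives the normal forms. The theory of connections is
used only in Section~\ref{subsec:mixed}.

\section{Difference modules and lattices}
\label{sec:review}

We begin with the rings over which decompositions will be defined, and with
some linear algebra over them.

\setcounter{theorem}{0}
\begin{convention}
Throughout, $\Lambda$ is a finitely generated abelian group, written
multiplicatively, acting on an integral noetherian scheme $X$ with function
field $K$. If $\Lambda$ acts on a ring $A$, a \emph{$\Lambda$-module over $A$}
is a finite projective $A$-module with a semilinear action of $\Lambda$. We
fix a $\Lambda$-module $M$ over $K$ of rank $r>0$, and a basis of $M$.
\end{convention}

\subsection{Modifications and fixed points}

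\begin{defn}
A \emph{modification} of $X$ is the blowup $\pi: Y \to X$ of a nonzero
$\Lambda$-stable coherent ideal $J$. The group $\Lambda$ acts on $Y$. We write
$Y^\Lambda$ for the set of points of $Y$, closed or not, that it fixes.
\end{defn}

\begin{remark} \label{R:compose}
Any two modifications are dominated by a third, obtained by multiplying the
ideals. A modification of a modification is again a modification. Indeed, let
$I$ be a nonzero stable ideal on $Y$. For $N$ large,
$I' = \pi_*(IJ^N\calO_Y)$ is a stable ideal contained in $J^N$ that generates
$IJ^N\calO_Y$. The blowup of $Y$ in $I$ is then the blowup of $X$ in $JI'$.
\end{remark}

\begin{defn}
For $y \in Y^\Lambda$, the group $\Lambda$ acts on the local ring
$(\calO_y,\gothm_y)$ and on its completion $\hO_y$. Put
\[
S_y = \{s \in \calO_y \setminus \{0\} : \lambda(s)/s \in \calO_y^\times
\mbox{ for all } \lambda \in \Lambda\}.
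\]
It suffices to test this condition on generators of $\Lambda$. Let $U_y$ be
the subgroup of $K^\times$ generated by $S_y$, and put
\[
K_y = S_y^{-1}\calO_y, \qquad \hK_y = S_y^{-1}\hO_y.
\]
We call $y$ \emph{admissible} if the $K_y$-span $M_y$ of the basis of $M$ is
stable under $\Lambda$. In that case, put
$\hM_y = \hK_y \otimes_{K_y} M_y$.

We use the same notation on any integral scheme with an equivariant birational
morphism to $X$. If a fixed point $y'$ lies above $y$, then
$S_y \subseteq S_{y'}$, so there is a map $\hK_y \to \hK_{y'}$.
\end{defn}

In the situations of Section~\ref{sec:forms}, $\hK_y$ is the usual ring of
formal power series with poles along the boundary divisor.

\subsection{Lattices}

\begin{defn}
Let $N$ be a finite projective $\hK_y$-module. A \emph{lattice} in $N$ is a
finitely generated $\hO_y$-submodule that spans $N$. If $L$ and $L'$ are
lattices, then $sL \subseteq L'$ for some $s \in S_y$. Let $\tau$ be a
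bijection of $N$ that is semilinear for some element of $\Lambda$. We say that
$\tau$ is
\begin{itemize}
\item \emph{bounded} if $\tau L \subseteq L$ for some lattice $L$;
\item \emph{unimodular} if $\tau L = L$ for some lattice $L$;
\item \emph{contracting} if $\tau L \subseteq L$ and
$\tau^n L \subseteq \gothm_y L$ for some lattice $L$ and some $n>0$.
\end{itemize}
\end{defn}

\begin{remark}
By taking images of lattices, we see that each of these properties passes to
quotients, to direct summands of $(N,\tau)$, and to tensor products. The
tensor product of a bounded operator and a contracting one is contracting.
\end{remark}

\begin{lemma} \label{L:hom}
Let $\phi: (N,\tau) \to (N',\tau)$ be a linear map commuting with $\tau$. If
$\tau$ is unimodular on one side and contracting on the other, then $\phi=0$.
\end{lemma}
\begin{proof}
Let $L$ and $L'$ be lattices as in the definitions. Multiplying $L'$ by an
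element of $U_y$ does not affect its properties, so we may assume
$\phi(L) \subseteq L'$. Fix $h>0$. For $n$ large, the contracting side gives
\[
\phi(\tau^n L) = \tau^n\phi(L) \subseteq \gothm_y^h L'.
\]
If $\tau L = L$, this says that $\phi(L) \subseteq \gothm_y^h L'$. If
$\tau L' = L'$, we get the same inclusion by applying $\tau^{-n}$. Now use
Krull's intersection theorem.
\end{proof}

\begin{lemma} \label{L:fitting}
Let $L$ be a free lattice with $\tau L \subseteq L$. Put
\[
L^u = \bigcap_n \tau^n L, \qquad L^c = \{x \in L : \tau^n x \to 0\}.
\]
Then $L = L^u \oplus L^c$, both summands are free, $\tau L^u = L^u$, and
$\tau^n L^c \subseteq \gothm_y L^c$ for $n$ large. Moreover, $L^u \neq 0$ if
$\tau$ is not nilpotent on $L/\gothm_y L$.
\end{lemma}
\begin{proof}
The module $L/\gothm_y^h L$ has finite length. Since $\tau$ is semilinear for
an automorphism, the kernels and images of its powers are submodules, and
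Fitting's lemma applies. The resulting decompositions are compatible as $h$
varies, so we may take the inverse limit. The summands are free because
$\hO_y$ is local.
\end{proof}

\section{The local approach to slope decompositions}
\label{sec:local}

We now state the main theorem, and reduce it to the existence of certain
algebraic data at each invariant valuation.

\subsection{The decomposition problem}

\begin{defn}
Let $\Sigma$ be a subgroup of $\Lambda$, and let
$\mu: \Sigma \to U_y/\calO_y^\times$ be a homomorphism. A $\Sigma$-module over
$\hK_y$ is \emph{pure of slope $\mu$} if it has a free lattice $E$ with
$\sigma E = \mu(\sigma)E$ for all $\sigma \in \Sigma$.

We say that $M$ has a \emph{good slope decomposition} at $y$ if $y$ is
admissible and there exist a subgroup $\Sigma$ of finite index, an element
$\sigma_0 \in \Sigma$, and a decomposition
\[
\hM_y = N_1 \oplus \cdots \oplus N_s
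\]
into nonzero $\Lambda$-submodules, such that $N_a$ is pure of slope $\mu_a$ as
a $\Sigma$-module, and
\[
\mu_{a+1}(\sigma_0)/\mu_a(\sigma_0) \in \gothm_y \qquad (a=1,\dots,s-1).
\]
Such a decomposition induces one at every fixed point above $y$.
\end{defn}

\begin{theorem} \label{T:main}
There exists a modification $Y$ of $X$ such that $M$ has a good slope
decomposition at every point of $Y^\Lambda$.
\end{theorem}

The theorem follows from Propositions~\ref{P:global} and~\ref{P:local} below.
Blowing up is necessary even when the system has poles only along a normal
crossings divisor.

\begin{example}
Let $\sigma_1,\sigma_2$ act on the affine plane by $x_i \mapsto qx_i$, with
$q$ not a root of unity, and put $t = x_1/x_2$. Let $\sigma_1\sigma_2$ act on
$M$ by the identity matrix, and let $\sigma_1$ act by
$\left(\begin{smallmatrix} 0 & -1 \\ 1 & t \end{smallmatrix}\right)$. Suppose
that there were a good slope decomposition at the origin, and pull it back to
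the blowup of the origin. At the fixed point $t=0$, the whole group preserves
a lattice. So all slopes are trivial and $s=1$. Then $t^{-1}\sigma_1$ would be
contracting at the fixed point $t=\infty$. But its matrix there reduces to
$\left(\begin{smallmatrix} 0 & 0 \\ 0 & 1 \end{smallmatrix}\right)$, which
contradicts Lemmas~\ref{L:hom} and~\ref{L:fitting}.
\end{example}

\subsection{An algebraic criterion}

\begin{defn} \label{D:datum}
Let $\sigma_1,\dots,\sigma_m$ be a basis of a free subgroup of $\Lambda$, and
put $\sigma = \sigma_1\cdots\sigma_m$. A \emph{leading datum} for
$\sigma_1,\dots,\sigma_m$ consists, for each $j=1,\dots,r$, of a basis $B_j$
of $\wedge^j M$ and elements $f_{j,1},\dots,f_{j,m} \in K^\times$. Put
$f_j = \prod_i f_{j,i}$ and $n_j = \binom{r}{j}$. The datum is \emph{valid} at
a fixed point $y$ if the following hold for all $i$ and $j$.
\begin{enumerate}
\item[(a)] The point $y$ is admissible, $B_j$ is a $K_y$-basis of
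$\wedge^j M_y$, and $f_{j,i} \in U_y$.
\item[(b)] The matrix of $f_{j,i}^{-1}\sigma_i$ on $B_j$ has entries in
$\calO_y$.
\item[(c)] The matrix of $(f_j^{-1}\sigma)^{n_j}$ on $B_j$ has an entry in
$\calO_y^\times$.
\item[(d)] If $g = f_1^{c_1}\cdots f_r^{c_r}$ with all
$|c_j| \leq 2(r+1)^r$, then $g$ or $g^{-1}$ lies in $\calO_y$.
\end{enumerate}
Condition (c) says that $f_j^{-1}\sigma$ is not nilpotent modulo $\gothm_y$.
We call the datum \emph{full} if the $\sigma_i$ generate a subgroup of finite
index.
\end{defn}

\begin{remark} \label{R:open}
Validity at $y$ is witnessed by finitely many elements of $K$ lying in
$\calO_y$. For instance, membership in $K_y$ is witnessed by a numerator, a
denominator $s$, and the elements $(\lambda(s)/s)^{\pm 1}$ for generators
$\lambda$ of $\Lambda$. Hence a datum that is valid at $y$ is valid at all
fixed points in a Zariski neighborhood of $y$, and at all fixed points above
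$y$.
\end{remark}

\begin{prop} \label{P:criterion}
Suppose that a leading datum for $\sigma_1,\dots,\sigma_m$ is valid at $y$.
Then $\hM_y = N_1 \oplus \cdots \oplus N_s$ for nonzero $\Lambda$-submodules
$N_a$, and there are free lattices $E_a \subseteq N_a$ and elements
$g_{a,i} \in U_y$ such that
\[
\sigma_i E_a = g_{a,i}E_a, \qquad g_{a+1}/g_a \in \gothm_y,
\quad \mbox{where } g_a = \prod_i g_{a,i}.
\]
In particular, if the datum is full, then $M$ has a good slope decomposition
at $y$.
\end{prop}
\begin{proof}
We construct the summands one at a time. Suppose that we have a decomposition
$\hM_y = P \oplus N'$ with $P = N_1 \oplus \cdots \oplus N_s$, stable under the
$\sigma_i$, in which $N_1,\dots,N_s$ have lattices as required. If $s>0$,
suppose also that $g_s^{-1}\sigma$ is contracting on $N'$. We start with
$s=0$. Let $j$ be the rank of $P$, and assume that $j<r$. Put
\[
d_i = \prod_{a \leq s} g_{a,i}^{\rank N_a}, \qquad
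g_{s+1,i} = f_{j+1,i}/d_i, \qquad d = \prod_i d_i.
\]
By induction, $g_{s+1}$ is a monomial in $f_1,\dots,f_r$ whose exponents are
at most $(r+1)^s$ in absolute value. Consider the operators
$\tau_i = f_{j+1,i}^{-1}\sigma_i$ and $\tau = f_{j+1}^{-1}\sigma$ on
\[
\wedge^{j+1}\hM_y = \bigoplus_{h=0}^{j} Q_h, \qquad
Q_h = \wedge^{j-h}P \otimes \wedge^{h+1}N'.
\]
They commute up to units of $\calO_y$, and $\tau$ is the product of the
$\tau_i$ up to a unit.

The operator $\tau$ is bounded on $Q_0 = \det P \otimes N'$, so
$g_{s+1}^{-1}\sigma$ is bounded on $N'$. For $h \geq 1$, the module $Q_h$ is a
quotient of
\[
\det P \otimes (P^\vee \otimes N')^{\otimes h} \otimes N',
\]
on which $\tau$ acts as
$d^{-1}\sigma \otimes \sigma^{\otimes h} \otimes g_{s+1}^{-1}\sigma$. Since
$g_s/g_a \in \calO_y$ for $a \leq s$, the operator $g_s\sigma$ is bounded on
$P^\vee$. Hence $\sigma$ is contracting on $P^\vee \otimes N'$, and $\tau$ is
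contracting on $Q_h$ for $h \geq 1$.

Let $L$ be the $\hO_y$-span of $B_{j+1}$. Write $L = L^u \oplus L^c$ as in
Lemma~\ref{L:fitting}; by (c), $L^u \neq 0$. The description of the summands
shows that each $\tau_i$ preserves them. The product of the $\tau_i$, in any
order, is surjective on $L^u$, so $\tau_i L^u = L^u$ for each $i$. Let $N^u$
and $N^c$ be the $\hK_y$-spans of $L^u$ and $L^c$. By Lemma~\ref{L:hom}, we
have $N^u \subseteq Q_0$, and $Q_h \subseteq N^c$ for $h \geq 1$. Therefore
\[
Q_0 = N^u \oplus (Q_0 \cap N^c).
\]
Tensoring with $(\det P)^\vee$ gives $N' = N_{s+1} \oplus N''$. Here $N_{s+1}$
has a nonzero free lattice $E_{s+1}$ with
$\sigma_i E_{s+1} = g_{s+1,i}E_{s+1}$, and $g_{s+1}^{-1}\sigma$ is contracting
on $N''$.

Suppose that $s>0$ and $g_{s+1}/g_s \notin \gothm_y$. Then
$g_s/g_{s+1} \in \calO_y$ by (d). So $g_{s+1}^{-1}\sigma$ is both contracting
and unimodular on $N_{s+1}$, contrary to Lemma~\ref{L:hom}. This completes the
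inductive step. The process stops when $j=r$.

It remains to see that the summands are stable under any $\lambda \in \Lambda$.
We have $\sigma(\lambda E_a) = g_a\lambda E_a$, because $g_a \in U_y$. Let
$b \neq a$, and put $c = \min\{a,b\}$. Then $g_c^{-1}\sigma$ is unimodular on
one of $\lambda N_a$ and $N_b$, and contracting on the other. By
Lemma~\ref{L:hom}, the projection $\lambda N_a \to N_b$ vanishes.
\end{proof}

\subsection{Invariant valuations}

Equivariant blowups are far from cofinal among all blowups. The next lemma
shows that they suffice near fixed points.

\begin{lemma} \label{L:valuation}
Let $(y_Y)$ be a point of $\varprojlim_Y Y^\Lambda$, where $Y$ runs over the
modifications of $X$. Then $V = \bigcup_Y \calO_{y_Y}$ is a valuation ring of
$K$, and every nonzero element of $V$ lies in $S_{y_Y}$ for some $Y$. In
particular, the associated valuation $v$ satisfies $v(\lambda f) = v(f)$ for
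all $\lambda \in \Lambda$ and $f \in K^\times$.
\end{lemma}
\begin{proof}
Let $y = y_Y$, and let $a,b \in \calO_y$ be nonzero. Choose a coherent ideal
on $Y$ with stalk $a\calO_y$, and let $I_a$ be the sum of its translates under
$\Lambda$. This is a stable ideal, and it is coherent because $Y$ is
noetherian. Since $y$ is fixed, its stalk at $y$ is generated by the elements
$\lambda(a)$. Define $I_b$ in the same way. Let $Y'$ be the blowup of
$I_aI_b(I_a+I_b)$, and put $y' = y_{Y'}$.

The ideal $I_a\calO_{y'}$ is principal, so one of the $\lambda(a)$ generates
it. As $\Lambda$ acts on $\calO_{y'}$ and preserves this ideal, every
$\lambda(a)$ generates it. Thus $a \in S_{y'}$, and likewise $b \in S_{y'}$.
Finally, $(I_a+I_b)\calO_{y'} = (a,b)$ is principal, so one of $a$ and $b$
divides the other in $\calO_{y'}$.
\end{proof}

\begin{defn}
We refer to a point of $\varprojlim_Y Y^\Lambda$, or to the associated $v$, as
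an \emph{invariant valuation}, and to $y_Y$ as its \emph{center} on $Y$. A
statement holds \emph{far along $v$} if it holds at the center on every
modification dominating some fixed one. A leading datum is \emph{valid at $v$}
if conditions (b) and (c) of Definition~\ref{D:datum} hold with $V$ in place
of $\calO_y$. By Lemma~\ref{L:valuation}, all four conditions then hold far
along $v$.
\end{defn}

\begin{prop} \label{P:global}
Suppose that at every invariant valuation, some full leading datum is valid.
Then the conclusion of Theorem~\ref{T:main} holds.
\end{prop}
\begin{proof}
Give each modification $Y$ its constructible topology, which is compact and
Hausdorff. The group $\Lambda$ acts by homeomorphisms, so $Y^\Lambda$ is
closed. Let $W_Y \subseteq Y^\Lambda$ be the set of points at which no full
leading datum is valid. By Remark~\ref{R:open}, the $W_Y$ are closed, and they
form an inverse system. Its limit is empty by hypothesis. A directed inverse
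limit of nonempty compact Hausdorff spaces is nonempty, so some $W_Y$ is
empty. Now apply Proposition~\ref{P:criterion}.
\end{proof}

\section{Solution of the local problem}
\label{sec:solution}

Fix an invariant valuation $v$, with valuation ring $(V,\gothm_V)$ and value
group $\Gamma$. We first construct leading data for one operator at a time.
The decompositions that they produce then tell us which generators to use for
the whole group.

\subsection{One operator}

\begin{lemma} \label{L:one}
Let $\lambda \in \Lambda$ act bijectively and semilinearly on a $K$-vector
space $N$ of dimension $n>0$, and let $e$ be a positive multiple of $n!$. Then
there exist $f \in K^\times$ and a basis of $N$, with $V$-span $L$, such that
$f^{-1}\lambda^e$ preserves $L$ and is not nilpotent on $L/\gothm_V L$.
\end{lemma}
\begin{proof}
Suppose first that $N$ has a basis $u_i = \lambda^i u$, for $i=0,\dots,n-1$.
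Write $\lambda^n u = \sum a_i u_i$, and put
\[
\gamma = \min_i \frac{v(a_i)}{n-i} \in \Gamma \otimes \QQ, \qquad
w\Bigl(\sum c_i u_i\Bigr) = \min_i \{v(c_i) + i\gamma\}.
\]
Then $w(\lambda x) \geq w(x) + \gamma$ for all $x$, and
$w(\lambda^n u) = n\gamma$. The graded module associated to $w$ has dimension
$n$ over the graded field associated to $v$, and $\lambda$ induces on it a
semilinear operator $\overline{\lambda}$ of degree $\gamma$. If a power of
$\overline{\lambda}$ killed the class of $u$, then $\overline{\lambda}$ would
be nilpotent. This would force $\overline{\lambda}^n = 0$, which is false.
Hence $w(\lambda^h u) = h\gamma$ for all $h \geq 0$.

Choose $f$ with $v(f) = e\gamma$, put $\tau = f^{-1}\lambda^e$, and write
$\tau u_j = \sum_i t_{ij}u_i$. Then $v(t_{ij}) \geq (j-i)\gamma$. Choose
$c_i \in K^\times$ with $w(c_iu_i) \geq 0$ and $c_0=1$. Let $L$ be the
$V$-span of all the vectors
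\[
c_{i_0}\, t_{i_1i_0} \cdots t_{i_hi_{h-1}}\, u_{i_h} \qquad (h \geq 0).
\]
It is stable under $\tau$ because $v$ is invariant, and $w \geq 0$ on it. The
product of the $t_{ij}$ around a closed cycle of indices lies in $V$. So $L$
is spanned by the finitely many vectors with no repeated index, and hence by
one multiple of each $u_i$. Since $u \in L$ and $w(\tau^h u) = 0$ for all $h$,
the operator $\tau$ is not nilpotent on $L/\gothm_V L$.

In general, $N$ has a $\lambda$-stable filtration whose successive quotients
are of the kind just treated. Among the elements $f$ found for the quotients,
take one of least valuation. Lift the bases of the quotients to $N$, and
rescale each by a scalar so that the block triangular matrix of
$f^{-1}\lambda^e$ has entries in $V$. One of its diagonal blocks is not
nilpotent modulo $\gothm_V$.
\end{proof}

\subsection{Several operators}

\begin{lemma} \label{L:chamber}
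Let $\Delta$ be a finite set of nonzero homomorphisms $\ZZ^m \to \Gamma$. Then
there exist linearly independent $\sigma_1,\dots,\sigma_m \in \ZZ^m$ such that
each $\delta \in \Delta$ is either positive at all of the $\sigma_i$ or
negative at all of them.
\end{lemma}
\begin{proof}
The image of $\delta$ is a nonzero finitely generated ordered group. It has a
largest proper convex subgroup, and the quotient embeds in $\RR$ as an ordered
group. We obtain a nonzero real linear form $\ell_\delta$ such that
$\ell_\delta(\sigma)>0$ implies $\delta(\sigma)>0$. Take the $\sigma_i$ in one
connected component of the complement in $\RR^m$ of the hyperplanes
$\ell_\delta=0$.
\end{proof}

\begin{prop} \label{P:local}
Some full leading datum is valid at $v$.
\end{prop}
\begin{proof}
The claim is trivial if $\Lambda$ is finite. Otherwise, let
$\lambda_1,\dots,\lambda_m$ be a basis of a free subgroup $\Sigma$ of finite
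index. Apply Lemma~\ref{L:one} to the exterior powers of $M$, and replace the
$\lambda_i$ by suitable powers. We obtain, for each $i$, a leading datum for
the single element $\lambda_i$ that is valid at $v$.

Let $y$ be a center far along $v$. Proposition~\ref{P:criterion} gives $m$
decompositions of $\hM_y$ into $\Lambda$-submodules. By Lemma~\ref{L:hom},
every endomorphism of the $\Lambda$-module $\hM_y$ preserves each of them, so
their projectors commute. Take their common refinement, and pass to exterior
powers. For each $j$, this gives a finite decomposition into $\Lambda$-modules
\[
\wedge^j\hM_y = \bigoplus_\nu Q_{j,\nu},
\]
where each summand comes with a homomorphism $\nu: \Sigma \to U_y$ such that
every $t_i = \nu(\lambda_i)^{-1}\lambda_i$ is unimodular on $Q_{j,\nu}$.

The $t_i$ commute up to units, and this lets us find one lattice for all of
them. Namely, suppose that $t_1,\dots,t_{i-1}$ map a lattice $L$ onto itself.
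Then $\sum_{h \in \ZZ} t_i^h L$ is contained in a lattice, so it is a lattice,
and $t_1,\dots,t_i$ map it onto itself. Thus $Q_{j,\nu}$ has a lattice
$L_{j,\nu}$, not necessarily free, with
\[
\sigma L_{j,\nu} = \nu(\sigma)L_{j,\nu} \qquad (\sigma \in \Sigma).
\]
All of this persists when we move $y$ further along $v$. After doing so and
discarding the summands that become zero, we may assume that each $Q_{j,\nu}$
remains nonzero at all later centers.

Apply Lemma~\ref{L:chamber} to those differences $v\circ\nu - v\circ\nu'$ that
are nonzero. We get a basis $\sigma_1,\dots,\sigma_m$ of a subgroup of finite
index in $\Sigma$. For each $j$, there is then an index $\nu_j$ such that
\[
v(\nu(\sigma_i)) \geq v(\nu_j(\sigma_i))
\]
for all $i$ and for all $\nu$ occurring in $\wedge^j\hM_y$. Put
$f_{j,i} = \nu_j(\sigma_i)$. Moving $y$ again, we may assume that all the
ratios $\nu(\sigma_i)/f_{j,i}$ lie in $\calO_y$. The operators
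$f_{j,i}^{-1}\sigma_i$ then preserve the lattice $\bigoplus_\nu L_{j,\nu}$, and
hence also
\[
L_j = \wedge^j M_y \cap \bigoplus_\nu L_{j,\nu}.
\]
By faithful flatness, $K_y \cap \hO_y = \calO_y$. So if $L^\circ$ is the
$\calO_y$-span of a basis of $\wedge^j M_y$, then
$sL^\circ \subseteq L_j \subseteq s^{-1}L^\circ$ for some $s \in S_y$. In
particular, $L_j$ is finitely generated and spans $\wedge^j M$. Its $V$-span
is therefore free; let $B_j$ be a basis. Condition (b) of
Definition~\ref{D:datum} holds over $V$ by construction.

Suppose that (c) failed over $V$ for some $j$. Then far along $v$, the
operator $f_j^{-1}\sigma_1\cdots\sigma_m$ would be contracting on
$\wedge^j\hM_y$. But it is unimodular on the nonzero summand $Q_{j,\nu_j}$,
which contradicts Lemma~\ref{L:hom}.
\end{proof}

This completes the proof of Theorem~\ref{T:main}.

\section{Normal forms}
\label{sec:forms}

It remains to describe the pure modules for the classical kinds of difference
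operators. In this section, $k$ is an algebraically closed field.

\subsection{The $q$-difference case}

\begin{convention}
Let $T = \GG_m^n$ over $k$, in any characteristic, and let $\Lambda$ be a
finitely generated Zariski dense subgroup of $T(k)$. Let $X$ be either a toric
variety for $T$ or $\Spec k[[x_1,\dots,x_n]]$. For $e \geq 1$, let $\Lambda_e$
be the inverse image of $\Lambda$ under the $e$-th power map of $T(k)$. If
$z_1,\dots,z_n$ is a basis of the characters of $T$ and $w_i^e = z_i$, then
$\Lambda_e$ acts on the monomials in $w_1,\dots,w_n$. We write this action as
$\lambda(w^b) = \lambda^b w^b$ for $b \in \ZZ^n$.
\end{convention}

\begin{theorem} \label{T:q}
There is a projective birational toric morphism $Y \to X$, with $Y$ regular,
that has the following property. Let $y$ be a closed fixed point of $Y$, with
toric coordinates $z_1,\dots,z_n$. Then for some $e$, putting $w_i^e = z_i$
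and $R = k[[w_1,\dots,w_n]][(w_1\cdots w_n)^{-1}]$, the module
$R \otimes \hM_y$ has a basis on which every $\lambda \in \Lambda_e$ acts by a
block diagonal matrix
\[
\bigoplus_{a=1}^s w^{\mu_a(\lambda)} C_{a,\lambda}, \qquad
C_{a,\lambda} \in \GL_{r_a}(k).
\]
Here the $\mu_a: \Lambda_e \to \ZZ^n$ are homomorphisms satisfying these
conditions.
\begin{enumerate}
\item[(a)] For some $\sigma_0 \in \Lambda_e$, each of the vectors
$\mu_{a+1}(\sigma_0) - \mu_a(\sigma_0)$ is nonzero with nonnegative entries.
\item[(b)] For all $\lambda,\sigma \in \Lambda_e$, the ratio
$\sigma^{\mu_a(\lambda)}/\lambda^{\mu_a(\sigma)}$ is a root of unity.
\end{enumerate}
\end{theorem}
\begin{proof}
Distinct monomials define distinct characters of $\Lambda$. Hence every stable
ideal on $X$ is monomial; in the formal case, one checks this modulo each
power of the maximal ideal. So the modification given by Theorem~\ref{T:main}
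is dominated by a regular projective toric one, which we take as $Y$. For the
same reason, the elements of $S_y$ are monomials times units. Thus
$\hK_y = k[[z]][(z_1\cdots z_n)^{-1}]$, and slopes take values in $\ZZ^n$.

Let $\Sigma$ be the subgroup in the good slope decomposition at $y$, and let
$e$ be its index. Written in terms of $w$, each slope extends uniquely to a
homomorphism $\Lambda \to \ZZ^n$, which we pull back to $\Lambda_e$. This
gives (a). Let $N$ be the extension to $R$ of one summand, with slope $\mu$
and free $k[[w]]$-lattice $E$. Let $\Sigma_e \subseteq \Lambda_e$ be the
inverse image of $\Sigma$, and let $\gothm$ be the maximal ideal of $k[[w]]$.

The $k$-linear operators $t_\lambda = w^{-\mu(\lambda)}\lambda$ on $N$ satisfy
\[
t_\lambda t_\sigma = c(\lambda,\sigma)\, t_\sigma t_\lambda, \qquad
c(\lambda,\sigma) = \sigma^{\mu(\lambda)}/\lambda^{\mu(\sigma)}.
\]
For $\lambda,\sigma \in \Sigma_e$, they act invertibly on $E/\gothm E$. Taking
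determinants gives $c(\lambda,\sigma)^{\rank N} = 1$. Since $c$ is
bimultiplicative, $c^d = 1$ on all of $\Lambda_e$ for some $d>0$. This proves
(b).

Let $\sigma_1,\dots,\sigma_m$ generate the group of $d$-th powers in
$\Sigma_e$. The $t_{\sigma_i}$ preserve $E$ and commute with every
$t_\lambda$. For $\chi \in (k^\times)^m$, let $N_\chi \subseteq N$ be their
joint generalized eigenspace. Multiplication by $w^b$ carries $N_\chi$ onto
$N_{\chi\theta(b)}$, where $\theta(b) = (\sigma_1^b,\dots,\sigma_m^b)$. The
map $\theta$ is injective, because the $\sigma_i$ generate a dense subgroup
of $T$.

Let $\chi_1,\dots,\chi_{\rank N}$ be the joint eigenvalues on $E/\gothm E$.
For $E' = w^{b_0}E$, the joint eigenvalues on the graded pieces of the
$\gothm$-adic filtration are the $\chi_j\theta(b)$ with $b \geq b_0$. Each
$\chi$ occurs at most $\rank N$ times in this list. The generalized
$\chi$-eigenspaces of the quotients $E'/\gothm^h E'$ therefore have bounded
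dimension. Their transition maps are surjective, and their inverse limit is
$N_\chi \cap E'$. We draw two conclusions. First, $E$ has a basis $(e_j)$ with
$e_j \in N_{\chi_j}$. Second, letting $E'$ grow,
\[
\dim_k N_\chi = \#\{j : \chi_j \in \chi\,\theta(\ZZ^n)\}.
\]
Multiply the $e_j$ by monomials so that any two of the $\chi_j$ that are
congruent modulo $\theta(\ZZ^n)$ become equal. By the dimension count, the
$k$-span of the new basis is a direct sum of spaces $N_\chi$. It is therefore
stable under every $t_\lambda$, as required.
\end{proof}

\begin{remark}
Suppose that $\Lambda = (q^{\ZZ})^n$, with $q$ not a root of unity. In the
original coordinates $x$, the slope of a block takes $q^h$ to $x^{Bh}$ for
$h \in \ZZ^n$, where $B$ is a rational matrix. Condition (b) says that $B$ is
symmetric. This is the form stated in the introduction.
\end{remark}

\subsection{Additive and mixed systems}
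\label{subsec:mixed}

\begin{convention}
Assume now that $k$ has characteristic $0$. Let
$H = \GG_a^m \times \GG_m^{n-m}$, let $\Lambda$ be a finitely generated
Zariski dense subgroup of $H(k)$, and let $X$ be a projective equivariant
compactification of $H$. On any scheme over $X$, the \emph{boundary} is the
inverse image of $X \setminus H$.

Let $x$ be a closed point at which the scheme is regular of dimension $n$ and
the boundary has strict normal crossings. Choose parameters $z_1,\dots,z_n$
such that $z_1\cdots z_l$ defines the boundary. Put $w_i^e = z_i$ for
$i \leq l$ and $w_i = z_i$ for $i>l$, and write
\[
R_{x,e} = k[[w_1,\dots,w_n]][(w_1\cdots w_l)^{-1}].
\]
\end{convention}

We use the following form of the theorem on connections. The existence of $Z$
is proved in \cite{good2} and its functoriality in \cite{good3}. The
description of the regular factors is \cite[Theorem~4.1.4]{good1}.

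\begin{theorem}[Kedlaya] \label{T:connections}
Let $N$ be a finite free module over
$k[[z_1,\dots,z_n]][(z_1\cdots z_l)^{-1}]$ with a flat connection. There is a
projective birational morphism $Z \to \Spec k[[z]]$, functorial for regular
morphisms, such that $Z$ is regular, the inverse image of $z_1\cdots z_l=0$
has strict normal crossings, and the following holds at each closed point $x$
of $Z$. For some $e$, the connection $R_{x,e} \otimes N$ is a direct sum of
connections with matrices of the form
\begin{equation} \label{eq:connection}
\Omega = d\varphi + \sum_i A_i \frac{dw_i}{w_i}.
\end{equation}
Here $i$ runs over the polar components at $x$, and $\varphi \in R_{x,e}$. The
$A_i$ are commuting matrices over $k$, none of which has two eigenvalues
differing by a nonzero integer. The elements $\varphi$ of different summands
are distinct modulo $k[[w]]$.
\end{theorem}

\begin{defn}
Let an abelian group $\Sigma$ act on the $k$-algebra $k[[w]]$, preserving each
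boundary component. For such a component $w_i=0$, let $u_{\sigma,i}$ be the
unit $\sigma(w_i)/w_i$ divided by its constant term. A $\Sigma$-module over
$R_{x,e}$ is \emph{of Euler type} if it has a basis on which each $\sigma$
acts by
\[
C_\sigma \prod_i \exp(A_i \log u_{\sigma,i}),
\]
where the $C_\sigma$ and the $A_i$ are commuting matrices over $k$. These
modules are the analogues of regular singular connections.
\end{defn}

\begin{theorem} \label{T:mixed}
There is a smooth projective equivariant compactification $Y \to X$ of $H$,
with strict normal crossings boundary, that has the following property. For
each closed fixed point $y \in Y$, there exist a subgroup $\Sigma$ of finite
index in $\Lambda$ and a $\Sigma$-equivariant projective birational morphism
$Z \to \Spec \hO_y$, with $Z$ regular and with strict normal crossings
boundary. For each closed point $x \in Z^\Sigma$, there exist $e$ and a
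subgroup $\Sigma'$ of finite index in $\Sigma$, whose action lifts to
$R_{x,e}$, such that
\[
R_{x,e} \otimes \hM_y \cong \bigoplus_\alpha F_\alpha \otimes P_\alpha
\]
as $\Sigma'$-modules, with each $F_\alpha$ of rank one and each $P_\alpha$ of
Euler type.
\end{theorem}
\begin{proof}
An ideal that is stable under $\Lambda$ is stable under $H$. So
Theorem~\ref{T:main}, followed by functorial resolution of singularities
\cite[Chapter~3]{kollar}, gives a compactification $Y$ on which $M$ has a good
slope decomposition at each fixed point $y$. A prime divisor with finite orbit
under $\Lambda$ is stable under $H$, and so lies in the boundary. Hence $S_y$
consists of the monomials in $z_1,\dots,z_l$ times units, and
$\hK_y = R_{y,1}$.

We first twist away the slopes. Let $N_a$ be a summand of rank $r_a$, pure for
a free subgroup $\Sigma$ of finite index with basis $(\sigma_i)$. On a
generator of the determinant of its lattice, $\sigma_i$ acts by
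$\mu_a(\sigma_i)^{r_a}$ times a unit. This element has an $r_a$-th root
$g_i \in \hK_y$. The operators $g_i\sigma_i$ on $\hK_y$ commute up to $r_a$-th
roots of unity, so their $r_a$-th powers commute. After shrinking $\Sigma$, we
thus have a $\Sigma$-module $F_a$ of rank one and slope $\mu_a$. Then
$N'_a = N_a \otimes F_a^\vee$ has a free lattice $E$ stable under $\Sigma$.

Next we put a connection on $N'_a$. Let $G_h$ be the Zariski closure of
$\Sigma$ in $H \times \GL_k(E/\gothm_y^h E)$. It is a commutative algebraic
group, and it acts on $E/\gothm_y^h E$ semilinearly for the action of $H$ on
$\calO_y/\gothm_y^h$. The maps $G_{h+1} \to G_h \to H$ are surjective, so they
are surjective on Lie algebras. We may therefore lift a basis
$\xi_1,\dots,\xi_n$ of $\Lie H$ compatibly to all the $\Lie G_h$. In the limit
we get operators $\nabla_1,\dots,\nabla_n$ on $E$. They commute with each
other and with $\Sigma$, and they satisfy the Leibniz rule for the vector
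fields $\xi_i$. These vector fields commute and trivialize the tangent bundle
of $H$. So the $\nabla_i$ define a flat connection on $N'_a$ that is invariant
under $\Sigma$.

Apply Theorem~\ref{T:connections} to $\bigoplus_a N'_a$. By functoriality,
$\Sigma$ acts on $Z$. Let $x \in Z^\Sigma$ be closed. A subgroup of finite
index preserves each boundary component at $x$. Its elements lift to
$R_{x,e}$, and the lifts commute up to central elements of order dividing $e$.
By taking $e$-th powers of lifts of a basis, we obtain an action of a subgroup
$\Sigma'$ of finite index.

There is no nonzero horizontal map between connections of the form
\eqref{eq:connection} whose elements $\varphi$ differ modulo $k[[w]]$. This
follows from the theory in one variable, applied along a polar component of
the difference. So $\Sigma'$ permutes the summands. After shrinking $\Sigma'$,
we may assume that it preserves each of them, and then
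$\sigma(\varphi) - \varphi \in k[[w]]$. Moreover, a horizontal endomorphism
$C = \sum_b C_b w^b$ of a summand is constant and commutes with the $A_i$.
Indeed, we have $b_iC_b + [A_i,C_b] = 0$ for all $i$, where $A_i=0$ for the
coordinates that do not define boundary components. The hypothesis on
eigenvalues gives $C_b=0$ for $b \neq 0$. Applying this to the projectors onto
the $N'_a$, we see that each $R_{x,e} \otimes N'_a$ is itself a direct sum of
$\Sigma'$-stable connections of the form \eqref{eq:connection}.

Let $G_\sigma$ be the matrix of $\sigma$ on one of these. Invariance of the
connection means that
\[
dG_\sigma + \Omega G_\sigma = G_\sigma\,\sigma(\Omega).
\]
Let $\psi_\sigma$ be $\sigma(\varphi) - \varphi$ minus its constant term, and
put
\[
D_\sigma = \exp(\psi_\sigma) \prod_i \exp(A_i \log u_{\sigma,i}).
\]
This matrix commutes with $\Omega$ and satisfies the same equation as
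$G_\sigma$. Hence $C_\sigma = G_\sigma D_\sigma^{-1}$ is a horizontal
endomorphism, so it is constant and commutes with the $A_i$. The families
$G_\sigma$, $\exp(\psi_\sigma)$ and $u_{\sigma,i}$ are all cocycles, so
$\sigma \mapsto C_\sigma$ is a homomorphism. The summand is thus the tensor
product of the module of rank one defined by $\exp(\psi_\sigma)$ and a module
of Euler type. Tensoring with $F_a$ finishes the proof.
\end{proof}

\begin{remark}
For $H$ a torus, Theorem~\ref{T:q} shows that the second modification is not
needed. For general $H$, we do not know whether it can be avoided by a better
choice of $Y$.
\end{remark}

\end{document}
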